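\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}\newtheorem*{AIuse}{AI Usage Statement}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\WW}{\mathbb W}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}
\newcommand{\rs}{\mathfrak r}
\newcommand{\EE}{\mathcal E}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\MM}{\mathcal M}
\newcommand{\Hm}{\mathcal H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Reg}{Reg}
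\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Dev}{Dev}
\title[Singular sets in Heisenberg groups]{Codimension Three for the Singular Set of\\Perimeter Minimizers in Heisenberg Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the singular set of a horizontal perimeter minimizer in $\HH^n$, $n\ge2$, has locally finite $(2n-2)$-dimensional measure, and hence codimension at least three in the boundary. The bound is attained in $\HH^2$.
\end{abstract}
\maketitle

\section{Introduction}
The regularity problem for horizontal perimeter in $\HH^n$ has two parts: to show that a minimizing boundary is smooth outside a closed set, and to determine how large that set can be. In Euclidean space the singular set has codimension at least seven \cite{Federer70}, with locally finite measure in that codimension \cite{NV}. In $\HH^1$, the closure of the characteristic set of a minimizing cone can have positive measure \cite{NGR}; see also \cite[Section~1]{Young}. For $n\ge2$, minimizers admit Lipschitz approximations and satisfy a height estimate \cite{Monti,MS,MV}, and Lipschitz vanishing-viscosity solutions of the intrinsic minimal graph equation are smooth \cite{CCM}. The related Bernstein problem for smooth hypersurfaces is studied in \cite{GV}. We prove that the singular set of an arbitrary minimizer has codimension at least three, and we determine its optimal size in $\HH^2$.

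The obstacle is the lack of a monotonicity formula. Blow-ups are not known to be cones, so dimension reduction does not produce symmetries. We use contact flows to reduce the problem to graphs, and we estimate graphs through penalized Riemannian approximations.

Write $\HH^n=\RR^{2n}\times\RR$, with $z=(x,y)$, $Jz=(-y,x)$ and
\[
 (z,t)\cdot(z',t')=(z+z',t+t'-\ip{Jz}{z'}).
\]
The left-invariant frame and the dilations are
\[
 X_i=\partial_{x_i}+y_i\partial_t,\qquad Y_i=\partial_{y_i}-x_i\partial_t,\qquad
 T=\partial_t,\qquad \delta_r(z,t)=(rz,r^2t).
\]
The horizontal gradient is $\nabla_H=\nabla_z-Jz\,\partial_t$, and the homogeneous dimension is $Q=2n+2$. Balls $B_r(q)$ and Hausdorff measures $\Hm^d$ refer to the Carnot--Carath\'eodory distance.

For a set $E$ of locally finite horizontal perimeter in an open set $\Omega$, write $\nabla_H\one_E=-\nu_E\mu_E$, where $\mu_E$ is the perimeter measure and $|\nu_E|=1$. We call $E$ a \emph{minimizer} in $\Omega$ if
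\[
 \mu_E(O)\le\mu_F(O)\qquad\text{whenever $O$ is open and }E\triangle F\Subset O\Subset\Omega.
\]
Put $\partial E=\supp\mu_E$, and let $\partial^*E$ be the reduced boundary of \cite{FSSC}. The set $\Reg E$ consists of the points near which $\partial E$ is a $C^\infty$ hypersurface without characteristic points, and $\Sing E=\partial E\setminus\Reg E$.

\begin{theorem}[Size of the singular set]\label{thm:main}
Let $n\ge2$ and let $E$ be a minimizer in $\Omega\subset\HH^n$. Then $\Reg E=\partial^*E$, and every compact set $K\subset\Omega$ satisfies
\begin{equation}\label{eq:main}
 \Hm^{2n-2}(K\cap\Sing E)<\infty.
\end{equation}
If $n\ge3$, this measure is zero. If $n=2$, then $K\cap\Sing E$ is covered by $O(r^{-2})$ balls of radius $r$ as $r\downarrow0$. Moreover, there is a minimizer in an open subset of $\HH^2$ whose boundary fails to be $C^3$ on a set of positive $\Hm^2$-measure.
\end{theorem}

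The boundary has dimension $2n+1$, so \eqref{eq:main} is a bound of codimension three. The model is the paraboloid $t=w(z)=\ip xy$, for which
\[
 \nabla w+Jz=(0,2x).
\]
It bounds a minimizer and is characteristic on the $n$-plane $\{x=0,\ t=0\}$. The last assertion of the theorem shows that the bound in $\HH^2$ remains optimal if smooth characteristic points are not counted as singular. For $n\ge3$ we do not determine the optimal dimension. The paraboloid and, for $n\ge4$, cylinders over the Simons cone show that it is at least $\max\{n,2n-6\}$.

Section~\ref{sec:identity} constructs, from the unit normal of a Riemannian graph, a vector field whose divergence is a sum of squares up to mean curvature terms. Section~\ref{sec:approx} transfers the resulting estimate to every bounded minimizing graph. Section~\ref{sec:flat} supplies a flatness criterion and a strong maximum principle. In Section~\ref{sec:contact}, contact variations show that, outside a set of codimension four, blow-ups are made of graphs. This proves the bound on the dimension. Section~\ref{sec:endpoint} uses the divergence identity a second time to obtain finite measure in $\HH^2$.

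The method comes from the proof of Pansu's conjecture by Chen, Kao and Lien \cite{CKL}; see also \cite{CKL2,CKL3}. They select a given nonsmooth minimizer by a pinning penalty, and they estimate its Riemannian approximations by an identity that is exact on the model. We also use their bound for second variations along contact flows. Our identity, Lemma~\ref{lem:identity}, is different from theirs. It is in the tradition of \cite{JL}, and its first term is the one used in second-order estimates such as \cite{CM}. Comparing a minimizer with its localized translates by unions and intersections is an idea of \cite{SV,CSV}. The flatness criterion follows the methods of De Giorgi and Savin \cite{Savin}, with slicing by subgroups as in \cite{MV}. The use of a regularity scale follows \cite{CN}.

\begin{AIuse}
This paper was written by an AI system. Its arguments have not been independently verified by a human.
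\end{AIuse}

\section{A divergence identity and the critical estimate}\label{sec:identity}
Throughout the paper $n\ge2$. Call an exponent $p$ \emph{admissible} if $2\le p<3$, or if $p=3$ and $n\ge3$. Let $U_R$ be the Euclidean ball of radius $R$ about the origin of $\RR^{2n}$. For a smooth function $w$ on an open subset of $\RR^{2n}$ and $\eps>0$, put
\[
 G=\nabla w+Jz,\qquad W=\sqrt{\eps^2+|G|^2},\qquad V=G/W,\qquad H=\Div V.
\]
Then $|G|\,dz$ is the horizontal area element of the graph $t=w(z)$. For the metric in which $X_i,Y_i,\eps T$ are orthonormal, $W\,dz$ is its normalized area element and $H$ is its mean curvature.

\begin{proposition}[Critical estimate]\label{prop:critical}
Let $w\in C^\infty(U_1)$ and $\eps>0$ satisfy
\begin{equation}\label{eq:hyp}
 \int_{U_1}W\,dz\le\Lambda,\qquad |H|\le\Lambda,\qquad \ip V{\nabla H}\ge-\Lambda.
\end{equation}
Then, for every admissible $p$,
\[
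 \int_{U_{1/4}}W^{1-p}\,dz\le C(n,p,\Lambda).
\]
\end{proposition}
The paraboloid has $H=0$ and $W^2=\eps^2+4|x|^2$. It shows that $p=3$ must be excluded when $n=2$.

\subsection{The divergence identity}
Put $S=D^2w$ and
\[
 M=DV=W^{-1}(I-V\otimes V)(S+J),\qquad \rho=|V|,\qquad \theta=1-\rho^2,\qquad m=2n-2.
\]
At a fixed point choose a unit vector $\nu$ with $V=\rho\nu$. In the splitting $\RR\nu\oplus\RR J\nu\oplus\{\nu,J\nu\}^\perp$, write
\begin{equation}\label{eq:blocks}
 S=\begin{pmatrix}\kappa&\beta&\bd^\top\\ \beta&\ell&\bc^\top\\ \bd&\bc&S'\end{pmatrix},
 \qquad
 A:=WM=\begin{pmatrix}\theta\kappa&\theta(\beta-1)&\theta\bd^\top\\ \beta+1&\ell&\bc^\top\\ \bd&\bc&S'+J\end{pmatrix}.
\end{equation}
Let $S_+$ and $S_-$ be the parts of $S'$ that commute and anticommute with $J$, and put $\gamma=\ip{J\bc}{\bd}$. Matrix norms are Hilbert--Schmidt norms. Since $|S'+J|^2=|S'|^2+m$,
\begin{equation}\label{eq:Mlower}
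 W|M|\ge1.
\end{equation}
Define the smooth vector fields
\begin{gather*}
 \lambda=M^\top JV,\qquad \YY=\ip\lambda V JV-\ip\lambda{JV}V,\\
 \XX=MV-J\lambda+\frac23\YY-\frac m3\frac{JV}{W}.
\end{gather*}
In the same splitting,
\begin{equation}\label{eq:components}
\begin{aligned}
 MV&=\frac\rho W(\theta\kappa,\beta+1,\bd),&
 J\lambda&=\frac\rho W(-\ell,\beta+1,J\bc),\\
 \YY&=\frac{\rho^3}W(-\ell,\beta+1,0),&
 \nabla W&=\rho(\kappa,\beta-1,\bd).
\end{aligned}
\end{equation}

\begin{lemma}[Sum of squares]\label{lem:identity}
Every smooth function $w$ satisfies
\begin{equation}\label{eq:identity}
 \Div\XX=\frac{\EE}{W^2}+\ip V{\nabla H}-\frac{2\rho^2\ell H}{3W},
\end{equation}
where
\[
\begin{split}
 \EE={}&\theta(\theta\kappa+\ell)^2+2\theta|\bd-J\bc|^2+2|S_+|^2
 +\rho^2\Bigl(\theta^2\kappa^2+\frac53\ell^2+\frac83|\bc|^2+\frac83\theta\beta^2\Bigr)\\
 &+\frac83\theta^2+\frac{(m-2)(m+4\theta)}3.
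\end{split}
\]
The identity also holds for $\eps=0$ on $\{G\ne0\}$.
\end{lemma}
\begin{proof}
For vectors $a,b$, the second derivatives of $V$ cancel in
\[
 \ip{\partial_a\lambda}b-\ip{\partial_b\lambda}a=2\ip{JMa}{Mb}.
\]
Hence, for an orthonormal basis $(e_i)$,
\begin{align*}
 \Div(MV)&=\tr M^2+\ip V{\nabla H},\qquad
 -\Div(J\lambda)=\sum_i\ip{JMe_i}{MJe_i},\\
 \Div\YY&=2\ip{JMJV}{MV}+\ip\lambda{MJV-JMV}
 +\ip\lambda V\tr(JM)-\ip\lambda{JV}H.
\end{align*}
From \eqref{eq:blocks} we read off
\begin{align*}
 \ip{JA\nu}{AJ\nu}&=\theta\kappa\ell-\theta(\beta^2-1)-\gamma,\\
 \sum_{e_i\perp\nu,J\nu}\ip{JAe_i}{AJe_i}&=|S_+|^2-|S_-|^2+m-2\theta\gamma,\\
 \ip{A^\top J\nu}{AJ\nu-JA\nu}&=(\beta+1)^2+\theta(\beta^2-1)+\ell^2-\theta\kappa\ell+|\bc|^2+\gamma,\\
 \tr(JA)&=\theta(\beta-1)-(\beta+1)-m.
\end{align*}
The four terms of $\XX$ therefore contribute
\begin{align}
 W^2\tr M^2&=\theta^2\kappa^2+\ell^2+2\theta(\beta^2-1+|\bd|^2)+2|\bc|^2+|S'|^2-m,\notag\\
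 -W^2\Div(J\lambda)&=2\theta\kappa\ell-2\theta(\beta^2-1)-2(1+\theta)\gamma+|S_+|^2-|S_-|^2+m,\notag\\
 W^2\Div\YY&=\rho^2\bigl[3\gamma+|\bc|^2+\ell^2-3\theta\kappa\ell+4\theta(\beta^2-1)\notag\\
 &\qquad\qquad-m(\beta+1)-\ell WH\bigr],\label{eq:divY}\\
 -W^2\Div(JV/W)&=m+2+2\rho^2(\beta-1).\label{eq:divZ}
\end{align}
Add these with weights $1,1,\frac23,\frac m3$. The terms linear in $\beta$ and the terms $|S_-|^2$ cancel, and the coefficient of $\gamma$ is $-4\theta$. Apart from $2|S_+|^2$, $\frac83\rho^2\theta\beta^2$ and the term containing $H$, there remain three groups:
\begin{align*}
 (\theta\kappa+\ell)^2-2\rho^2\theta\kappa\ell+\tfrac23\rho^2\ell^2
 &=\theta(\theta\kappa+\ell)^2+\rho^2(\theta^2\kappa^2+\tfrac53\ell^2),\\
 2\theta|\bd|^2-4\theta\gamma+(2+\tfrac23\rho^2)|\bc|^2
 &=2\theta|\bd-J\bc|^2+\tfrac83\rho^2|\bc|^2,\\
 \tfrac13m(m+2)-\tfrac43m\rho^2-\tfrac83\rho^2\theta
 &=\tfrac83\theta^2+\tfrac13(m-2)(m+4\theta).
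\end{align*}
This proves \eqref{eq:identity}.
\end{proof}

\subsection{The quantitative estimate}
\begin{proof}[Proof of Proposition~\ref{prop:critical}]
Since $(S+J)^\top=S-J$ and $0\le I-V\otimes V\le I$,
\[
 \Div(MG-2JV)=\tr\bigl(M(S+J)^\top\bigr)+\ip G{\nabla H}\ge W|M|^2-\Lambda W.
\]
The field on the left has length at most $W|M|+2$. Multiply by the square of a cutoff, integrate, and apply Young's inequality. With \eqref{eq:Mlower}, this gives
\begin{equation}\label{eq:basic}
 \int_{U_{3/4}}|M|\,dz\le\int_{U_{3/4}}W|M|^2\,dz\le C.
\end{equation}
Next, $|\XX|\le C|M|$, and \eqref{eq:identity} gives $\Div\XX\ge\EE/(2W^2)-C$. A second cutoff yields
\begin{equation}\label{eq:energy}
 \int_{U_{1/2}}\frac{\EE}{W^2}\,dz\le C.
\end{equation}
If $n\ge3$, then $\EE\ge8/3$ and the proof is complete.

Let $n=2$ and $\sigma=3-p\in(0,1]$. Put
\[
 \XX'=\XX+\frac13\YY-\Bigl(\frac13+\frac{3\sigma}2\Bigr)\frac{JV}W,
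 \qquad \psi=\min\{W,1\}^\sigma.
\]
The right side of \eqref{eq:divZ} is now $2\rho^2(\beta+1)+4\theta$. The quantity $\rho^2(|\theta\kappa\ell|+\ell^2+|\bc|^2+\theta\beta^2)$ is at most $C\EE$. Thus \eqref{eq:components}--\eqref{eq:divZ} give
\begin{align*}
 W^2\Div\XX'&\ge\rho^2[3\sigma(\beta+1)+\gamma]-C\EE-CW^2,\\
 W\ip{\XX'}{\nabla W}
 &=\rho^2\bigl[\theta\kappa^2+\theta\kappa\ell-\theta(\beta^2-1)
 +(\beta-1)(\beta-\tfrac32\sigma)+|\bd|^2-\gamma\bigr].
\end{align*}
Moreover,
\begin{gather*}
 3(\beta+1)+(\beta-1)(\beta-\tfrac32\sigma)
 =(\beta+1)^2-\tfrac32\sigma(\beta+1)+2+3\sigma\ge2,\\
 \sigma|\bd|^2+(1-\sigma)\gamma\ge-|\bc|^2/\sigma,
 \qquad 2\rho^2+\theta^2\ge1.
\end{gather*}
Since $\theta^2\le\EE$, on $\{W<1\}$ we obtain
\[
 \Div(\psi\XX')\ge\sigma W^{\sigma-2}-C\EE/W^2-C.
\]
Almost everywhere on $\{W\ge1\}$ we have $\nabla\psi=0$. There $|\beta+1|+|\gamma|\le C|A|^2$ gives
\[
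 \Div(\psi\XX')\ge-CW|M|^2-C\EE/W^2-C.
\]
Finally $|\psi\XX'|\le C|M|$. Integrating against a cutoff supported in $U_{1/2}$, and using \eqref{eq:basic} and \eqref{eq:energy}, bounds the integral of $W^{\sigma-2}=W^{1-p}$ over $U_{1/4}$.
\end{proof}

\section{Smooth approximations of minimizing graphs}\label{sec:approx}
We use the following standard facts; see \cite{FSSC,GN} for finite perimeter and \cite{Monti,MV} for minimizers. Perimeter is lower semicontinuous, satisfies the coarea formula, and obeys
\begin{equation}\label{eq:submodular}
 \mu_{E\cap F}+\mu_{E\cup F}\le\mu_E+\mu_F.
\end{equation}
If $E$ is a minimizer, $q\in\partial E$ and $B_{2r}(q)\subset\Omega$, then
\begin{equation}\label{eq:density}
\begin{gathered}
 \min\{|B_r(q)\cap E|,|B_r(q)\setminus E|\}\ge cr^Q,\\
 cr^{Q-1}\le\mu_E(B_r(q))\le Cr^{Q-1}.
\end{gathered}
\end{equation}
We always take the open representative of a minimizer. Its topological boundary in $\Omega$ is $\partial E$ and has zero volume. Every sequence of minimizers has a subsequence converging in $L^1_{\rm loc}$ to a minimizer, and by \eqref{eq:density} the boundaries converge locally in the Kuratowski sense.

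\begin{proposition}[Integrability of the vertical derivative]\label{prop:graph}
Let $f$ be bounded and let $E=\{t<f(z)\}$ be a minimizer in $U_2\times\RR$. In $U_{1/4}\times\RR$ one has $T\one_E=-\alpha\mu_E$, where $\alpha\in L^p(\mu_E)$ for every admissible $p$.
\end{proposition}

A bounded function $f$ has a subgraph of locally finite horizontal perimeter exactly when $f\in BV_{\rm loc}$, and then $\mu_E(O\times\RR)=|Df+Jz|(O)$ \cite{SCV}. Let $|f|\le L$.

We make the pinning function of \cite[Section~3]{CKL} monotone in $t$. The open set $E$ is a countable union of lower half-cylinders over Euclidean balls. For each of them choose a smooth nonnegative function with bounded derivatives, nonincreasing in $t$ and positive exactly on that half-cylinder. Do the same with nondecreasing functions and the upper half-cylinders outside $\overline E$. Sum each family with rapidly decreasing coefficients and subtract the first sum from the second. The result is a smooth function $\Psi$ on $U_2\times\RR$ with
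\[
 \Psi<0\ \text{in }E,\qquad \Psi>0\ \text{outside }\overline E,\qquad
 \partial_t\Psi\ge0,\qquad \|\Psi\|_{C^1}\le1.
\]
The penalty
\[
 \mathscr P(w)=\int_{U_1}\int_{f(z)}^{w(z)}\Psi(z,t)\,dt\,dz
\]
is convex and nonnegative. It vanishes only if $w=f$ almost everywhere in $U_1$.

\begin{lemma}[The penalized Dirichlet problem]\label{lem:dirichlet}
Let $\varphi\in C^\infty(\overline U_1)$ with $|\varphi|\le L$, and let $0<\eps\le1/(1+L)$. There is $w\in C^\infty(\overline U_1)$ with $|w|\le L$ and
\begin{equation}\label{eq:dirichlet}
 H=\Psi(z,w)+\eps w\quad\text{in }U_1,\qquad w=\varphi\quad\text{on }\partial U_1.
\end{equation}
\end{lemma}
\begin{proof}
The argument is that of \cite{CHY} for $H=0$. Write $H=\tr(\mathsf aD^2w)$, where $\mathsf a=W^{-1}(I-V\otimes V)$. By \cite[Theorem~13.8]{GT}, it suffices to bound in $C^1$ all solutions of the problems in which both right sides of \eqref{eq:dirichlet} are multiplied by $s\in[0,1]$. For $s=0$ the solution is zero. For $s>0$, the sign of $\Psi$ gives $|w|\le L$, and hence $|H|\le2$.

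As $k\to\infty$, the mean curvature of $s\varphi\pm k(1-|z|^2)$ tends to $\mp(2n-1)/|z|$ uniformly on $\{1/2\le|z|\le1\}$. Since $2n-1>2$, these functions are barriers on this annulus for large $k$. They bound $|\nabla w|$ on $\partial U_1$.

For a unit vector $a$, the function $v=\partial_aw+\ip{Ja}z$ satisfies $\nabla v=\partial_aG$. Therefore
\[
 \Div(\mathsf a\nabla v)=s\bigl[\partial_a\Psi+(\partial_t\Psi+\eps)\partial_aw\bigr].
\]
At an interior maximum of $v$ this gives $\partial_aw\le1/\eps$. The $C^1$ bound follows, and Schauder theory gives smoothness.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:graph}]
Choose $R\in(1,2)$ with $|Df|(\partial U_R)=0$. Mollification gives smooth $f_j\to f$ in $L^1(U_R)$ with $|f_j|\le L$ and
\[
 \int_{U_R}|\nabla f_j+Jz|\,dz\longrightarrow|Df+Jz|(U_R).
\]
Take $\eps_j\downarrow0$, let $w_j$ solve \eqref{eq:dirichlet} with boundary values $f_j$, and extend $w_j$ by $f_j$. By convexity, $w_j$ minimizes $\int_{U_1}(W+\eps_jw^2/2)\,dz+\mathscr P(w)$ for its boundary values. Comparison with $f_j$ gives
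\begin{equation}\label{eq:pinning}
 \int_{U_R}W_j\,dz+\mathscr P(w_j)\le|Df+Jz|(U_R)+o(1).
\end{equation}
A subsequence converges in $L^1$ to a function $w$ equal to $f$ outside $U_1$. Minimality of $E$ gives $|Dw+Jz|(U_R)\ge|Df+Jz|(U_R)$. Lower semicontinuity in \eqref{eq:pinning} then forces $\mathscr P(w)=0$, so $w=f$.

Let $\mu_j$ be the image of $W_j\,dz$ under $z\mapsto(z,w_j(z))$. Lower semicontinuity gives $\liminf\mu_j(O)\ge\mu_E(O)$ for open $O\subset U_R\times\RR$, and the total masses converge by \eqref{eq:pinning}. Hence $\mu_j\rightharpoonup\mu_E$.

In $U_1$ we have $|H_j|\le2$ and
\[
 \ip{V_j}{\nabla H_j}=\ip{V_j}{\nabla_z\Psi}+(\partial_t\Psi+\eps_j)\ip{V_j}{G_j-Jz}\ge-3.
\]
Thus \eqref{eq:hyp} holds uniformly in $j$. For $\varphi\in C_c^\infty(U_{1/4}\times\RR)$ and $p'=p/(p-1)$, H\"older's inequality and Proposition~\ref{prop:critical} give
\[
 \Bigl|\int_ET\varphi\Bigr|=\lim_j\Bigl|\int\varphi(z,w_j)\,dz\Bigr|
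 \le C\lim_j\|\varphi\|_{L^{p'}(\mu_j)}=C\|\varphi\|_{L^{p'}(\mu_E)}.
\]
The conclusion follows by duality.
\end{proof}

\section{Flatness and the strong maximum principle}\label{sec:flat}
In this section put $h=x_1$, $y=y_1$ and $\tau=t-x_1y_1$, and let $z'$ denote the other horizontal coordinates. The variable $\zeta=(y,z',\tau)$ ranges over the Carnot group $\WW=\RR\times\HH^{n-1}$, of homogeneous dimension $Q-1$. In the coordinates $(h,\zeta)$,
\[
 X_1=\partial_h,\qquad Y_1=\partial_y-2h\partial_\tau,
\]
and the remaining fields form the horizontal gradient $\nabla'$ of $\HH^{n-1}$. Let $\Delta=\partial_y^2+\Delta'$ be the sub-Laplacian of $\WW$. Put
\[
 D_r=\{|y|<r,\ |z'|<r,\ |\tau|<r^2\},\qquad \mathcal C_r=(-r,r)\times D_r.
\]
We say that $E$ is \emph{$e$-close} to a function $P(\zeta)$ in $\mathcal C_r$ if $\{h<P-e\}\subset E\subset\{h<P+e\}$ there.

\begin{proposition}[Flatness criterion]\label{prop:flat}
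For every integer $l\ge1$ there are $0<\bar e_l<\bar r_l<1$ and $C_l$ with the following property. If a minimizer $E$ in $\mathcal C_1$ is $\bar e_l$-close to $0$ there, then $E=\{h<\phi(\zeta)\}$ in $\mathcal C_{\bar r_l}$, with $\|\phi\|_{C^{l,1/4}}\le C_l$ in the Euclidean norm.
\end{proposition}

Write $N_f=\nabla_Hf/|\nabla_Hf|$ and define the mean curvature operator
\[
 \MM[P](\zeta)=-(\Div N_{h-P})(P(\zeta),\zeta).
\]
It is a smooth function of $\zeta$ and the $2$-jet of $P$. It vanishes at $P=0$, and its linearization there is $\Delta$.

\subsection{Comparison and harmonic approximation}
\begin{lemma}[Comparison]\label{lem:comparison}
Let $E$ be a minimizer in an open set $O$. Let $\eta\ge0$ be Lipschitz with $E\cap\{\eta>0\}\Subset O$, and let $N$ be a smooth horizontal unit field. Then
\begin{equation}\label{eq:comparison}
\begin{aligned}
 \int\eta\,d\mu_E&\le\int_E|\nabla_H\eta|,\\
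 \frac12\int\eta|\nu_E-N|^2\,d\mu_E&\le\int_E\bigl(|\nabla_H\eta|-N\eta-\eta\Div N\bigr).
\end{aligned}
\end{equation}
If $f$ is smooth, $f|_{\overline E}$ has a local maximum at $q\in\partial E$, and $\nabla_Hf(q)\ne0$, then $\Div N_f(q)\le0$.
\end{lemma}
\begin{proof}
We may assume $\eta\le1$. Comparing $E$ with the superlevel sets of $(1-\eta)\one_E$ gives the first inequality. Subtracting the Gauss--Green formula for $\eta N$ gives the second. For the last assertion, make the maximum strict by subtracting $|\cdot-q|^4$. Then $N=N_f$ and $\eta=(f-f(q)+s)_+$ give $\int_E\eta\Div N_f\le0$ for small $s>0$.
\end{proof}

\begin{lemma}[Harmonic approximation]\label{lem:harmonic}
Let $e_j\downarrow0$, let $P_j\to0$ in $C^\infty(\overline D_1)$, and suppose $\sup_{D_1}|\MM[P_j]|=o(e_j)$. Let $E_j$ be minimizers that are $e_j$-close to $P_j$ in $\mathcal C_1$. There is a smooth function $u$ on $D_1$, with $|u|\le1$ and $\Delta u=0$, such that along a subsequence $E_j$ is $o(e_j)$-close to $P_j+e_ju$ in $\mathcal C_{1/2}$.
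\end{lemma}
\begin{proof}
We take $j$ large and often omit it. Put $c=(h-P)/e$, and let $g$ be the indicator of $E$ in the coordinates $(c,\zeta)$. In this proof $\|\cdot\|$ is the total variation in these coordinates.

\emph{Step 1: energy bounds.} Put $N=N_{h-P}$. On $\{|c|\le3\}$ the hypotheses give $\Div N=o(e)$. At fixed $c$, the fields $\nabla'$ and $L=\partial_y-2h\partial_\tau$ are horizontal, bounded and orthogonal to $N$. Since $dh=e\,dc$,
\[
 \partial_cg=-\ip{\nu_E}{X_1}\mu_E,\qquad
 |\nabla'g|+|Lg|\le Ce^{-1}|\nu_E-N|\mu_E.
\]
Let $\varphi(\zeta)\ge-3$ be a fixed smooth function equal to $2$ outside a compact subset of $D_1$. Let $\Lambda\ge1$ bound $|\nabla_H\varphi|$ on $\{|c|\le3\}$. For a nondecreasing Lipschitz function $\chi$ vanishing on $(-\infty,0]$, put
\[
 \eta=\chi(c-\varphi),\qquad I=\int g\,\chi'(c-\varphi)\,dc\,d\zeta.
\]
We have $\nabla_H\eta=e^{-1}\chi'[\nabla_H(h-P)-e\nabla_H\varphi]$. Hence $|\nabla_H\eta|\le2\chi'/e$ and $|\nabla_H\eta|-N\eta\le e\Lambda^2\chi'$. The first inequality in \eqref{eq:comparison} gives $\int\eta\,d\mu_E\le2I$. Thus $\|\partial_c(\eta g)\|\le3I$, and $\int\eta g\le CI$ because $\eta g$ is supported in $\{-3\le c\le1\}$. The second inequality now gives
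\begin{equation}\label{eq:excess}
 \int\eta|\nu_E-N|^2\,d\mu_E\le Ce^2\Lambda^2I.
\end{equation}
By Cauchy--Schwarz,
\begin{equation}\label{eq:BV}
 \int\eta g+\|\partial_c(\eta g)\|\le CI,\qquad
 \|\nabla'(\eta g)\|+\|L(\eta g)\|\le C\Lambda I.
\end{equation}
We shall also use the identity
\begin{equation}\label{eq:dy}
 \partial_yv=Lv+2\partial_\tau(hv)-2(\partial_\tau P)v.
\end{equation}

\emph{Step 2: compactness.} Take $\chi(s)=\min\{s_+,1\}$ and $\varphi=-3$ on a given compact set. Then $\partial_cg_j$, $\nabla'g_j$ and $L_jg_j$ are locally bounded measures in $(-2,2)\times D_1$. Average $g_j$ smoothly over right translations by elements of $\HH^{n-1}$ of length at most $s$. This changes $g_j$ by $O(s)$ in $L^1_{\rm loc}$, uniformly in $j$. For fixed $s$, the averages are locally bounded in Euclidean $BV$ by \eqref{eq:dy}. Hence a subsequence of $g_j$ converges in $L^1_{\rm loc}$. By \eqref{eq:excess}, the positive part of $\partial_cg_j$ tends to zero. The limit is therefore the indicator of a set $\{c<u(\zeta)\}$, with $|u|\le1$.

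\emph{Step 3: an upper bound.} Fix $c_0\in[-1,1]$ and a box $\zeta_0D_r\Subset D_1$. Choose $\varphi\ge c_0$ equal to $c_0$ on $\zeta_0D_{r/2}$ and to $2$ outside $\zeta_0D_r$, so that $\Lambda=C/r$ for large $j$. For $s\ge0$ put
\[
 A_s=\{g=1,\ c>\varphi+s\},\qquad \mathsf m(s)=|A_s|,\qquad a=-\mathsf m'(s).
\]
Let $\chi$ tend to the indicator of $(s,\infty)$ through linear ramps. For almost every $s$, \eqref{eq:BV} then holds with $\one_{A_s}$ and $a$ in place of $\eta g$ and $I$.

Let $v(c,y)$ be the measure of the section of $A_s$ in $\HH^{n-1}$. The isoperimetric inequality of $\HH^{n-1}$, and Gagliardo's inequality in the plane combined with \eqref{eq:dy}, give
\[
 \iint v^{1-\frac1{2n}}\le\frac{Ca}r,\qquad
 \iint v^2\le\|\partial_cv\|\,\|\partial_yv\|\le\frac{Ca^2}r.
\]
H\"older's inequality yields $\mathsf m\le Cr^{-1}(-\mathsf m')^{Q/(Q-1)}$. Hence $\mathsf m(s)=0$ for $s\ge C(r^{1-Q}\mathsf m(0))^{1/Q}$.

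Let $u^*(\zeta)$ be the largest $c$ such that $(c,\zeta)$ is a subsequential limit of points of the sets $\{g_j=1\}$. This function is upper semicontinuous, and $u\le u^*$ almost everywhere. We have shown that
\begin{equation}\label{eq:upper}
 u^*(\zeta_0)\le c_0+C\Bigl(r^{1-Q}\int_{\zeta_0D_r}(u-c_0)_+\Bigr)^{1/Q}.
\end{equation}
Thus $u^*=u$ at the Lebesgue points of $u$. The same argument for the complements gives $u_*=u$ there, where $u_*$ is the corresponding lower limit.

\emph{Step 4: the limit equation.} Suppose $\varphi$ is smooth and $u^*-\varphi$ has a strict local maximum at $\zeta_0$. Along a subsequence, $c-\varphi$ has local maxima on $\overline E_j$, with bounded values $k_j$, at points over $\zeta_j\to\zeta_0$. Lemma~\ref{lem:comparison} gives
\[
 0\le\MM[P_j+e_j(\varphi+k_j)](\zeta_j)=e_j\bigl(\Delta\varphi(\zeta_0)+o(1)\bigr).
\]
Perturbation by multiples of $y^2$ now shows that $u^*$ obeys comparison with $\Delta$-harmonic functions. Such a function satisfies $\Delta u^*\ge0$ in distributions \cite[Chapters~7--8]{BLU}. Likewise $\Delta u_*\le0$. Hence $\Delta u=0$, and $u$ is smooth by H\"ormander's theorem. Every point is then a Lebesgue point, so $u^*=u_*=u$ everywhere. This is the asserted closeness.
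\end{proof}

\subsection{Polynomial approximation}
\begin{proof}[Proof of Proposition~\ref{prop:flat}]
Put $k=2l$ and give $\tau$ degree two. Consider polynomials $P$ of degree at most $k$ with $P(0)=0$, normed by the sum of the absolute values of their coefficients. Let $\Pi$ denote the Taylor polynomial of degree $k-2$ at the origin, and put
\[
 \mathscr S=\{P:\Pi\MM[P]=0\}.
\]
If $\mathsf I$ denotes double integration from $y=0$, then $\sum_i\mathsf I^{i+1}(-\Delta')^i$ is a right inverse of $\Delta$ on polynomials. Thus $\Pi\MM$ is a submersion near $0$. The rescaling $P^r=r^{-1}P\circ\delta_r$ preserves $\mathscr S$, because $\MM[P^r]=r\MM[P]\circ\delta_r$. For $P\in\mathscr S$ we have $\MM[P]=(1-\Pi)(\MM[P]-\Delta P)$. For small $P\in\mathscr S$ and $r\le1$, it follows that
\begin{equation}\label{eq:residual}
 \sup_{D_1}|\MM[P^r]|\le C\|P\|^2r^k.
\end{equation}

Suppose $0\in\partial E$ and $E$ is $e$-close to $0$ in $\mathcal C_1$. We claim that, for suitable $\vartheta\le1/4$ and small $e$, there are $P_i\in\mathscr S$ such that, with $r_i=\vartheta^i$,
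\begin{equation}\label{eq:iteration}
\begin{gathered}
 E\text{ is $er_i^{k+1/2}$-close to $P_i$ in }\mathcal C_{r_i},\\
 \|P_{i+1}^{r_i}-P_i^{r_i}\|\le Cer_i^{k-1/2}.
\end{gathered}
\end{equation}
Start with $P_0=0$. The second condition keeps $\|P_i\|\le Ce$.

Given $P_i$, put $\widehat P=P_i^{r_i}$ and $\widehat e=er_i^{k-1/2}$. By \eqref{eq:residual}, $|\MM[\widehat P]|\le Ce\widehat e$. Fix $b>0$. If $e$ is small enough, independently of $i$, Lemma~\ref{lem:harmonic} shows that $\delta_{1/r_i}E$ is $b\widehat e$-close to $\widehat P+\widehat eu$ in $\mathcal C_{1/2}$. Here $\Delta u=0$, $|u|\le1$ and $|u(0)|\le b$.

The Taylor polynomial $R$ of $u-u(0)$ of degree $k$ is harmonic. Interior estimates give $\|R\|\le C$ and $|u-R|\le b+C\vartheta^{k+1}$ on $D_\vartheta$. Since $\Pi\MM[\widehat P+\widehat eR]=O(e\widehat e)$, we can choose $P_{i+1}^{r_i}\in\mathscr S$ within $Ce\widehat e$ of $\widehat P+\widehat eR$. Then \eqref{eq:iteration} persists provided
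\[
 2b+C\vartheta^{k+1}+Ce\le\vartheta^{k+1/2}.
\]
Choosing $\vartheta$, $b$ and $e$ in this order proves the claim. The limit $P$ of the $P_i$ satisfies $|h-P|\le Cr^{k+1/2}$ on $\partial E\cap\mathcal C_r$.

If $e$ is small, this applies after left translation and a fixed dilation at every boundary point $q$ near the origin. Locally the Carnot--Carath\'eodory distance is at most $C|q'-q|^{1/2}$. We obtain polynomials $P_q$ of bounded degree and coefficients with
\[
 |h'-P_q(\zeta')|\le C|q'-q|^{l+1/4}\qquad\text{for nearby }q'=(h',\zeta')\in\partial E.
\]
Choose $\bar r_l$ small and then $\bar e_l<\bar r_l$. Every $h$-line in $\mathcal C_{\bar r_l}$ meets $\partial E$, and the last estimate makes $\partial E$ the graph of a Lipschitz function $\phi$ there. Thus $|\phi(\zeta')-P_q(\zeta')|\le C|\zeta'-\zeta|^{l+1/4}$ for $q=(\phi(\zeta),\zeta)$. Campanato's characterization of H\"older spaces \cite{Campanato} completes the proof.
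\end{proof}

Write $E^{q,r}=\delta_{1/r}(q^{-1}E)$. A \emph{blow-up} at $q$ is a limit of these sets along a sequence $r\downarrow0$. Unitary rotations act transitively on the vertical half-spaces through the origin. Proposition~\ref{prop:flat} therefore has two consequences.
\begin{enumerate}
\item[(R1)] A boundary point is regular if and only if one of its blow-ups is a vertical half-space. By the blow-up theorem of \cite{FSSC}, $\Reg E=\partial^*E$. Thus $\Reg E$ is dense in $\partial E$, and $\Sing E$ is null for $\mu_E$ and, by \eqref{eq:density}, for $\Hm^{Q-1}$.
\item[(R2)] If minimizers $E_j$ converge to $E$ and $q\in\Reg E$, then near $q$ the boundaries $\partial E_j$ are eventually regular and converge in $C^2$.
\end{enumerate}
By Lemma~\ref{lem:comparison}, the mean curvature vanishes on $\Reg E$.

\subsection{The strong maximum principle}
\begin{lemma}[Contact at a regular point]\label{lem:smp}
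Let $E$ be a minimizer in $\Omega$ and $q\in\Reg E$. There is a neighbourhood $O$ of $q$ with the following property. If $F$ is a minimizer in $\Omega$ with $q\in\partial F$, and $F\subset E$ or $F\supset E$, then $F=E$ in $O$.
\end{lemma}
\begin{proof}
By taking complements, it suffices to treat $F\subset E$. Choose coordinates in which $E=\{h<\phi\}$ in $\mathcal C_r$, and put $\Gamma=\partial E\cap\mathcal C_r$. Let $\mathcal L$ be the linearization of $\MM$ at $\phi$. Its principal part is a positive definite quadratic expression in the fields $\partial_y-2\phi\partial_\tau$ and $\nabla'$. These fields are bracket generating because $n\ge2$.

We first prove $\Gamma\subset\partial F$. Otherwise $\Gamma\cap\partial F$ projects to a nonempty proper closed set $Z\subset D_r$. A closed set is invariant under every smooth field that is orthogonal to all its exterior normals \cite[Th\'eor\`eme~2.1]{Bony}. Hence some closed Euclidean ball $\{|\zeta-\zeta_1|\le R\}\subset D_r$ meets $Z$ at a single point $\zeta_0$, where one of our fields is transverse to its boundary. For large $k$, the function
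\[
 \varphi=\exp(-k|\zeta-\zeta_1|^2)-\exp(-kR^2)
\]
has $\mathcal L\varphi(\zeta_0)>0$. For $s>0$, maximize $h-\phi+s\varphi$ over the part of $\overline F$ in a small closed neighbourhood of $(\phi(\zeta_0),\zeta_0)$. Let $sb_s$ be the maximum, attained at $(h_s,\zeta_s)$. Then $0\le b_s\le\varphi(\zeta_s)$ and $h_s-\phi(\zeta_s)\to0$ as $s\downarrow0$. Thus $\zeta_s\to\zeta_0$ and $b_s\to0$. Lemma~\ref{lem:comparison} gives
\[
 0\le\MM[\phi-s(\varphi-b_s)](\zeta_s)=-s\bigl(\mathcal L\varphi(\zeta_0)+o(1)\bigr),
\]
a contradiction.

Put $F'=E\setminus F$. It is empty near each point of $\Gamma\cap\Reg F$, and by (R1) these are almost all the points of $\Gamma$. Hence $\mu_F=\mu_E+\mu_{F'}$ in $\mathcal C_r$. If $F''$ is a competitor for $F'$, then $E\setminus F''$ is a competitor for $F$, with perimeter at most $\mu_E+\mu_{F''}$. Thus $F'$ is a minimizer in $\mathcal C_r$. Since $\Gamma\not\subset\partial F'$, the first part gives $q\notin\partial F'$. Therefore $F=E$ near $q$.

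If no neighbourhood worked for all $F$, there would be sets $F_j$ with $\partial F_j'$ approaching $q$. A limit $F$ would satisfy $q\in\partial F\cap\partial F'$, which we have excluded.
\end{proof}

\section{Contact variations and reduction to graphs}\label{sec:contact}
\begin{proposition}[Dimension bound]\label{prop:dimension}
Every minimizer $E$ satisfies $\Hm^{Q-1-p}(\Sing E)=0$ for every admissible $p$.
\end{proposition}
The proof takes two successive blow-ups. The first is made of graphs and vertical cylinders. By Proposition~\ref{prop:graph} the second is a vertical cylinder, to which Euclidean theory applies.

\subsection{Ordered blow-ups}
For an open set $O$, put
\[
 \Dev(F;O)=\sup\{\mu_F(O)-\mu_{F'}(O):F'\triangle F\Subset O\}.
\]
Suppose $F_j\to F$ in $L^1_{\rm loc}$ with locally bounded perimeters, and $\Dev(F_j;B_R)\to0$ for every $R$. Then $F$ is a minimizer in $\HH^n$. Indeed, let $\xi$ be a cutoff equal to one near $F'\triangle F$. Comparison of $F_j$ with the superlevel sets of $\xi\one_{F'}+(1-\xi)\one_{F_j}$ gives $\int\xi\,d\mu_{F_j}\le\int\xi\,d\mu_{F'}+o(1)$.

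Write $F+aT$ for the vertical translate of $F$ by $a$. For $\Theta\subset\RR$, put
\[
 F_\Theta=\bigcap_{a\in\Theta\cap\mathbb Q}(F+aT).
\]
Enumerate the nonempty finite subsets of $\mathbb Q$ as $\Theta_1,\Theta_2,\dots$. Call $F$ \emph{ordered} if all the sets $F_{\Theta_i}$ and $(F^c)_{\Theta_i}$ are minimizers in $\HH^n$. By compactness, the same then holds with any interval of positive length in place of $\Theta_i$. Call $F$ \emph{$k$-ordered} if
\[
 \Dev(F_{\Theta_i};B_k)<1/k,\qquad \Dev((F^c)_{\Theta_i};B_k)<1/k\qquad(i\le k).
\]
A limit of $k_j$-ordered minimizers, with $k_j\to\infty$ and domains exhausting $\HH^n$, is ordered.

\begin{lemma}[Counting by contact variations]\label{lem:count}
Let $E$ be a minimizer in $\Omega$, let $K\subset\Omega$ be compact, and fix $k$. For small $r$, the points $q\in K$ for which $E^{q,r}$ is not $k$-ordered are covered by $Cr^{5-Q}$ balls of radius $r$, with $C$ independent of $r$.
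\end{lemma}
\begin{proof}
Choose an open set $O\Subset\Omega$ and $\xi\in C_c^\infty(O)$ equal to one near $K$. The flow $\Phi_s$ of $\frac12J\nabla_H\xi+\xi T$ preserves the horizontal distribution. Near $K$ it is vertical translation by $s$. A change of variables gives
\[
 \mu_{\Phi_sE}(O)=\int_O|\mathsf C_s\nu_E|\,d\mu_E,
\]
where $\mathsf C_s$ is $\det D\Phi_s$ times the inverse transpose of the horizontal part of $D\Phi_s$. These matrices are smooth and invertible. Hence the excess
\[
 \operatorname{ex}(\Phi_sE):=\mu_{\Phi_sE}(O)-\mu_E(O)
\]
is smooth in $s$. It has a minimum at zero, so it is $O(s^2)$.

Every set agreeing with $E$ outside $\supp\xi$ has nonnegative excess. Thus \eqref{eq:submodular} gives $\operatorname{ex}(F\cap F')\le\operatorname{ex}(F)+\operatorname{ex}(F')$ for such sets, and
\[
 \operatorname{ex}\Bigl(\bigcap_{a\in\Theta_i}\Phi_{ar^2}E\Bigr)\le Cr^4\qquad(i\le k).
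\]
The same holds with $E^c$ in place of $E$. The deviations of any one of these $2k$ sets in disjoint balls have sum at most its excess. If $E^{q,r}$ is not $k$-ordered, one of them has deviation at least $r^{Q-1}/k$ in $B_{kr}(q)$. A $2kr$-separated set of such points therefore has at most $Cr^{5-Q}$ elements.
\end{proof}

Call $F$ \emph{monotone} if $T\one_F\le0$. Such a set is the subgraph of a function with values in $[-\infty,\infty]$.

\begin{lemma}[Monotone pieces]\label{lem:pieces}
Let $E$ be ordered. Then $F^+=E_{[0,\infty)}$ and $F^-=(E^c)_{[0,\infty)}$ are monotone minimizers, and
\[
 \partial E\subset\partial F^+\cup\partial F^-,\qquad
 \Sing E\subset\Sing F^+\cup\Sing F^-.
\]
If $T\one_E=0$ near a point $q\in\Reg E$, then $q\in\partial E_{\RR}$.
\end{lemma}
\begin{proof}
The sets $F^\pm$ are monotone minimizers by their definition. Suppose $T\one_E\le0$ near $q\in\Reg E$. Take $O$ from Lemma~\ref{lem:smp}, so small that $T\one_E\le0$ in $O$. Choose a rational $a>0$ such that the downward vertical segment of length $a$ from $q$ lies in $O$.

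If $E_{[0,ia]}=E$ in $O$, then $E_{[0,(i+1)a]}=(E_{[0,ia]})_{[0,a]}$ agrees with $E$ near $q$. It is a minimizer contained in $E$, so by Lemma~\ref{lem:smp} it agrees with $E$ in all of $O$. By induction $F^+=E$ in $O$, and $q\in\partial F^+$. If $T\one_E=0$ near $q$, the same induction with $[-ia,ia]$ gives $q\in\partial E_\RR$.

Likewise $q\in\partial F^-$ if $T\one_E\ge0$ near $q$. The vertical component of the normal is continuous on $\Reg E$, so points of these two kinds are dense in $\partial E$. This proves the first inclusion. If $q\in\partial E\cap\Reg F^+$, Lemma~\ref{lem:smp} and $E\supset F^+$ give $q\in\Reg E$. The same holds for $F^-$, which proves the second inclusion.
\end{proof}

\subsection{Dimension reduction}
Suppose $F=F_0\times\RR$ is a minimizer in $\HH^n$. Then $F_0$ minimizes Euclidean perimeter in $\RR^{2n}$. To see this, replace $F_0$ by a competitor for $|t|<R$ and let $R\to\infty$; the perimeter added on $\{t=\pm R\}$ stays bounded. The singular set of $F_0$ is empty for $n\le3$ and has dimension at most $2n-8$ otherwise. If $n=2$ and $\partial F_0\ne\emptyset$, then $F_0$ is a half-space \cite[Chapters~11 and~17]{Giusti}. The vertical direction adds two to the dimension, so
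\begin{equation}\label{eq:cylinder}
 \Hm^{Q-4}(\Sing F)=0\qquad\text{if }T\one_F=0\text{ in }\HH^n.
\end{equation}

\begin{lemma}[Persistence of singularities]\label{lem:federer}
Let $E$ be a minimizer and $Z\subset\Sing E$, with $\Hm^d(Z)>0$. There is a blow-up $F$ at a point of $Z$, along dyadic radii, with $\Hm^d(\Sing F)>0$.
\end{lemma}
\begin{proof}
This is Federer's argument \cite{Federer70}. At $\Hm^d$-almost every $q\in Z$, the Hausdorff content satisfies $\limsup_{r\to0}r^{-d}\Hm^d_\infty(Z\cap B_r(q))>0$. The radii may be taken dyadic. Let $F$ be a blow-up along them. By (R2), every open cover of $\overline B_1\cap\Sing F$ eventually covers $\overline B_1\cap\Sing E^{q,r}$. Hence $\Hm^d_\infty(\Sing F)>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dimension}]
Put $d=Q-1-p\ge Q-4$.

First let $E$ be as in Proposition~\ref{prop:graph}. The finite measure $|\alpha|^p\mu_E$ on $U_{1/4}\times\RR$ vanishes on $\Sing E$. By the Vitali covering lemma, $\Hm^d$-almost every singular point $q$ there satisfies $\int_{B_r(q)}|\alpha|^p\,d\mu_E=o(r^d)$. H\"older's inequality and \eqref{eq:density} give $|T\one_E|(B_r(q))=o(r^{Q-2})$. Since
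\begin{equation}\label{eq:Tscaling}
 |T\one_{E^{q,r}}|(B_R)=r^{2-Q}|T\one_E|(B_{Rr}(q)),
\end{equation}
every blow-up at $q$ is a vertical cylinder. By \eqref{eq:cylinder} and Lemma~\ref{lem:federer}, $\Sing E$ is $\Hm^d$-null in $U_{1/4}\times\RR$.

Next let $E=\{t<f\}$ be a monotone minimizer in $\HH^n$. As $a\to\pm\infty$, the translates $E+aT$ converge to minimizing vertical cylinders $E^{-\infty}\subset E\subset E^{+\infty}$. Let $q=(z,t)\in\Sing E$. If $q$ lies on the boundary of either cylinder, it is singular for that cylinder by Lemma~\ref{lem:smp}. These points form a null set by \eqref{eq:cylinder}. Otherwise, for large $a$, a neighbourhood of $q$ is contained in $E+aT$ and misses $E-aT$. Then $f$ is bounded near $z$, and the first case applies after a translation and a dilation. Thus $\Hm^d(\Sing E)=0$.

Finally let $E$ be arbitrary. By Lemma~\ref{lem:count} and $\sum_j2^{-j(d+5-Q)}<\infty$, the following holds for $\Hm^d$-almost every $q$: for each $k$, the set $E^{q,2^{-j}}$ is $k$-ordered for all large $j$. Every dyadic blow-up at such a point is ordered. Its singular set is $\Hm^d$-null by Lemma~\ref{lem:pieces} and the monotone case. Lemma~\ref{lem:federer} completes the proof.
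\end{proof}

\section{The endpoint estimate and optimality}\label{sec:endpoint}
In this section $n=2$, so $Q=6$. For a minimizer $E$ in a bounded open set $\Omega$ and $q\in\Omega$, define the regularity scale
\[
 \rs(q)=\sup\bigl\{r>0:B_r(q)\subset\Omega,\ |T\one_E|\le r^{-1}\mu_E\text{ in }B_r(q)\bigr\},
\]
with $\sup\emptyset=0$. This function is $1$-Lipschitz. On $\Reg E$ we have $T\one_E=-\alpha\mu_E$ with $\alpha$ smooth, and $|\alpha|\rs\le1$. Where $\alpha\ne0$, the boundary is locally a smooth graph $t=w(z)$. There we use the notation of Section~\ref{sec:identity} with $\eps=0$, so that
\[
 H=0,\qquad W=1/|\alpha|,\qquad dz=W^{-1}d\mu_E.
\]

\begin{proposition}[Endpoint estimate]\label{prop:endpoint}
For every compact $K\subset\Omega$ there is $C$ such that $\mu_E(K\cap\{\rs<s\})\le Cs^3$ for all $s>0$.
\end{proposition}
Proposition~\ref{prop:dimension} gives every exponent below three. This allows us to integrate the divergence identity on $\Reg E$ against a weight that decays slowly at the singular set.

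\subsection{The regularity scale}
\begin{lemma}[Properties of the regularity scale]\label{lem:scale}
Let $K\subset\Omega$ be compact.
\begin{enumerate}
\item[(i)] The zero set of $\rs$ is $\Sing E$. For each $c>0$, the Hessian $S$ is bounded on $\{|\alpha|\rs\ge c\}$.
\item[(ii)] For each $d\in(2,3)$, $\mu_E(K\cap\{\rs<s\})=O(s^{5-d})$.
\item[(iii)] There are $c,C>0$ such that, for every $s>0$, the set
\[
 Z_s=\{q\in K\cap\partial E:s\le\rs<2s,\ |\alpha|\rs<c\}
\]
is covered by at most $C/s$ balls of radius $s/4$ centred in it.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Suppose minimizers $E_j$ in $B_1$ converge to $F$, with $0\in\partial E_j$ and $\rs_{E_j}(0)\ge1$. Then $|T\one_F|(B_r)\le Cr^5$ for small $r$. By \eqref{eq:Tscaling}, the blow-ups of $F$ at $0$ are vertical cylinders, hence half-spaces. Thus $0\in\Reg F$, and the convergence is $C^2$ near $0$. A constant sequence shows that $\rs=0$ on $\Sing E$, and clearly $\rs>0$ elsewhere. Since $S$ is invariant under left translations and dilations, the same compactness gives its bound.

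(ii) For $0<s\le1$, let $\mathsf N(s)$ be the supremum of $s^{d-5}\mu_F(B_1\cap\{\rs_F<s\})$ over all minimizers $F$ in $B_2$. By Proposition~\ref{prop:dimension}, $\overline B_1\cap\Sing F$ has a finite cover by balls centred in $\overline B_1$, with radii $r_i\le1/4$ and $\sum r_i^d\le1/2$. By (R2), on the rest of $\overline B_1$ the regularity scales of all minimizers near $F$ are bounded below. Compactness gives $s_0>0$ such that, for every $F$, a family of this kind with $r_i\ge s_0$ covers $B_1\cap\{\rs_F<s_0\}$. Rescaling each ball yields
\[
 \mathsf N(s)\le\tfrac12\sup_{[4s,1]}\mathsf N\qquad(s\le s_0).
\]
Since $\mathsf N$ is bounded on $[s_0,1]$, it is bounded on $(0,1]$.

(iii) We claim that for some $k$ there is no point $q\in K\cap\partial E$ and $s<1/k$ such that
\[
 s\le\rs(q)<2s,\qquad |\alpha(q)|\rs(q)<1/k,\qquad E^{q,s}\text{ is $k$-ordered}.
\]
Then Lemma~\ref{lem:count} proves (iii) for small $s$, and the remaining scales are trivial.

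If the claim fails, a sequence of rescalings with $1\le\rs(0)<2$ converges to an ordered set $F$. By the proof of (i), $0\in\Reg F$ and $\alpha_F(0)=0$. By Lemmas~\ref{lem:pieces} and~\ref{lem:smp}, either $F$ or its complement is monotone near $0$. Write $F=\{h<\phi\}$ there. The function $\partial_\tau\phi$ solves the linearized equation $\mathcal L\partial_\tau\phi=0$, has one sign, and vanishes at $0$. By Bony's maximum principle \cite{Bony}, it vanishes near $0$.

Lemma~\ref{lem:pieces} now gives $0\in\partial F_\RR$, so the minimizing cylinder $F_\RR\subset F$ is a half-space. By Lemma~\ref{lem:smp}, all dilates of $F$ agree with $F_\RR$ in one fixed neighbourhood of $0$. Hence $F=F_\RR$. By (R2), the regularity scales at $0$ of the rescalings tend to infinity, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:endpoint}]
Choose $\xi\in C_c^\infty(\Omega;[0,1])$ equal to one on $K$, and apply Lemma~\ref{lem:scale} to $\supp\xi$. For each dyadic $s$ and each ball $B$ in the cover of $Z_s$, take a cutoff $\chi_B$ equal to one on $B$ and supported in the doubled ball, with $s|\nabla_H\chi_B|+s^2|T\chi_B|\le C$. Put
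\[
 \chi=\xi\prod_B(1-\chi_B)\qquad\text{on }\Reg E.
\]
The product is locally finite because $\rs$ is comparable to $s$ on the doubled balls. On $\supp\chi$ we have $\rs\le W\le\rs/c$ and $|S|\le C$.

Along a graph, the $z$-gradient of an ambient function is $\nabla_H+GT$. Hence $|\nabla\chi_B|\le C/s$ on $\supp\chi$. Parts (ii) and (iii) of the lemma give
\begin{equation}\label{eq:cutoff}
 \int\frac{|\nabla\chi|}{W}\,dz
 \le C\int_{\supp\xi}\rs^{-2}\,d\mu_E+C\sum_{s\ \rm dyadic,\ s\le C}s^{-1}s^{-3}s^5<\infty.
\end{equation}

For $s>0$ and a small $\sigma>0$, put
\[
 \psi=\frac{W^\sigma}{W^\sigma+s^\sigma},\qquad
 \omega=W\psi'(W)=\sigma\psi(1-\psi),\qquad
 \mathcal Z=\psi\XX-\omega\frac{JV}W.
\]
Here $\theta=0$ and $\rho=1$. Equations \eqref{eq:components}, \eqref{eq:identity} and \eqref{eq:divZ} give
\[
 W^2\Div\mathcal Z=\psi\EE
 +\omega\Bigl[\frac43+\frac23(\beta+1)^2+|\bd|^2+\frac13\kappa\ell-\gamma\Bigr]
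 -W\omega'(W)(\beta-1).
\]
We have $\EE\ge\ell^2+|\bc|^2$, $\omega\le\sigma\psi$ and $|W\omega'|\le\sigma\omega$. Since $S$ is bounded on $\supp\chi$,
\[
 \omega\bigl(|\kappa\ell|+|\gamma|\bigr)\le C\omega\sqrt\EE\le\psi\EE+C\sigma\omega.
\]
We may therefore fix $\sigma$, independently of $s$, so that $W^2\Div\mathcal Z\ge\omega$ on $\supp\chi$. Also $|\mathcal Z|\le C\psi/W$ there.

Let $\eta$ be a cutoff vanishing on $[0,1]$ and equal to one on $[2,\infty)$. The function $\chi\,\eta(W/a)$ has compact support in $\Reg E\cap\{\alpha\ne0\}$, so we can integrate by parts against it. By Lemma~\ref{lem:scale}(ii), the term containing $\eta'$ is $O(a^{\sigma-3}a^{5-d})$ for fixed $s$. It tends to zero with $a$ if $d<2+\sigma$. Hence \eqref{eq:cutoff} gives
\[
 \int\chi\,\omega W^{-3}\,d\mu_E\le C,
\]
with $C$ independent of $s$.

Now let $s$ be dyadic. On $\supp\chi\cap\{s\le\rs<2s\}$, $W$ is comparable to $s$ and $\omega$ is bounded below. The part of $K\cap\{s\le\rs<2s\}$ where $\chi=1$ thus has measure at most $Cs^3$. The part where $\chi<1$ has measure at most $Cs^4$ by Lemma~\ref{lem:scale}(iii). Summing over dyadic scales, and using $\mu_E(\Sing E)=0$, completes the proof.
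\end{proof}

\subsection{An example and the proof of the theorem}
\begin{lemma}[A plane of nonsmooth points]\label{lem:example}
There is a minimizer in $\{|x|<1\}\subset\HH^2$ whose boundary contains the plane $\{x=0,\ t=0\}$ and is not $C^3$ near any point of it.
\end{lemma}
\begin{proof}
We perturb the paraboloid by the method of \cite{CHS}. For $w=\ip xy+g(x)$ we have $G=(\nabla g,2x)$. In polar coordinates $(r,\vartheta)$ for $x$, the equation $\Div(G/|G|)=0$ takes the form
\[
 r^2g_{rr}+g_{\vartheta\vartheta}=r^2\mathcal R(r^{-2}g).
\]
Here $\mathcal R$ is a smooth function of the $2$-jet in the variables $(\log r,\vartheta)$, and it vanishes to third order at zero.

The indicial roots of the left side satisfy $b(b-1)=k^2$ with $k\in\mathbb Z$. The number $3$ is not a root. The left side therefore has a bounded right inverse from $r^3C^{0,1/2}$ to $r^3C^{2,1/2}$, with H\"older norms taken on the half-cylinder $\log r\le0$. Let $b=(1+\sqrt{17})/2\in(2,3)$ be the positive root for $k=2$. Since $3b-4>3$, the contraction principle gives, for small $a>0$, a solution
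\[
 g=ar^b\sin2\vartheta+g_1,\qquad g_1\in r^3C^{2,1/2}.
\]
This function is $C^2$, but it is not $C^3$ near $x=0$.

The horizontal field with coefficients $-G/|G|$ has unit length, depends only on $x$, and is the outer normal of $\{t<w\}$ where $x\ne0$. It is divergence free off $\{x=0\}$. As this set has codimension two, the field is divergence free in distributions. Mollifying it in $x$ and applying the Gauss--Green formula shows that $\{t<w\}$ is a minimizer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The equality $\Reg E=\partial^*E$ is (R1). For $n\ge3$, Proposition~\ref{prop:dimension} with $p=3$ gives $\Hm^{2n-2}(\Sing E)=0$.

Let $n=2$. The statement is local, so we may assume $\Omega$ bounded. For small $r$, take a maximal $2r$-separated subset of $K\cap\Sing E$. The balls of radius $r$ about its points are disjoint and lie in $\{\rs<r\}$. Each has perimeter measure at least $cr^5$ by \eqref{eq:density}. Proposition~\ref{prop:endpoint}, applied to a compact neighbourhood of $K$, bounds their number by $Cr^{-2}$. This proves the covering estimate and \eqref{eq:main}.

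Finally, the plane in Lemma~\ref{lem:example} is a horizontal subgroup isometric to $\RR^2$, so it has positive $\Hm^2$-measure.
\end{proof}

\end{document}
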